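\documentclass[11pt]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\ha}{\widehat{\alpha}}
\newcommand{\hs}{\widehat{s}}
\newcommand{\he}{\widehat{\varepsilon}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\ov}{\overline}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Alcove model and exclusion processes]{The quantum alcove model and multispecies exclusion processes in all Lie types}
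\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multiline queues of Ferrari and Martin give the stationary distribution of the multispecies TASEP on a ring. We solve the corresponding problem for all affine Weyl groups, with rates given by the Kac labels or their duals and with arbitrary asymmetry, using a weighted version of the quantum alcove model of Lenart and Lubovsky. It follows that the stationary probabilities of Lam's weighted chain count admissible subsets, and that the limiting direction of his reduced random walk is given by Dynkin indices of Kirillov--Reshetikhin crystals. We then turn to the process with open boundaries, and construct multiline queues for any number of species and general boundary rates.
\end{abstract}
\maketitle

\section{Introduction}

In the \emph{multispecies asymmetric simple exclusion process} (ASEP), neighboring particles are exchanged at a rate which depends on the order of their species. If only one order permits an exchange, the process is totally asymmetric (TASEP). A basic problem is to write the stationary distribution as a sum of explicit nonnegative terms. On a ring, this was solved for the TASEP by the \emph{multiline queues} of Ferrari and Martin \cite{FM}, and for the ASEP by Martin \cite{Mar}.

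The ring is the type $A$ member of a family of Markov chains on Weyl groups. Lam \cite{Lam} showed that such a chain governs the direction in which a reduced random walk on alcoves escapes. He also suggested that the features seen in type $A$, such as the integrality of the normalized probabilities, should be sought in other types with the Kac labels as rates. The direction was found in type $A$ by Ayyer and Linusson \cite{AL}, and in types $B$, $C$, $D$ by Aas, Ayyer, Linusson, and Potka \cite{AALP}, who worked with two-species projections. The family also contains the ASEP with \emph{open boundaries}. For one and two species its stationary distribution is well understood \cite{DEHP,CMW}. For more species, there are descriptions by Koornwinder polynomials \cite{CGGW} and by matrix products \cite{FRV}, and Mandelshtam and Valencia-Porras \cite{MV} have announced type $C$ multiline queues for the TASEP with all rates equal to $1$. As far as we know, no analogue of the Ferrari--Martin theorem was available for an arbitrary root system, or for general boundary rates.

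We derive one from the \emph{quantum alcove model} of Lenart and Lubovsky \cite{LL}. Their idea is to fold an alcove path according to paths in the quantum Bruhat graph. The diamond property of this graph treats the lowest root like a simple root, so the folded paths carry a root operator for each node of the \emph{affine} Dynkin diagram. We use this as follows. The strings of the $p$th operator show that the probability flow of color $p$ into a state is a derivative of a generating function in the direction of the coroot $\alpha_p^\vee$. The affine simple coroots are linearly dependent at level zero, so these flows cancel. We carry out the argument with weighted folds, which allows for partial asymmetry and for boundary parameters. The outcome is a positive formula for the stationary distribution (Theorem \ref{thm:main}), and a formula for the velocity as a second moment (Theorem \ref{thm:velocity}).

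The first application concerns Lam's chain (Theorem \ref{thm:lam}). We prove the integrality in all types. In the untwisted types, we identify the partition function with the size of a tensor product of \emph{Kirillov--Reshetikhin (KR) crystals}, and give a uniform formula for the limiting direction. In type $A$, the link between multiline queues and KR crystals is due to Kuniba, Maruyama, and Okado \cite{KMO}.

The last section treats open boundaries. We make the formula explicit for the five-parameter ASEP. For the TASEP, we show that it reduces to the Ferrari--Martin rule on a doubled ring, applied to independent pairs of columns (Theorem \ref{thm:queue}). A single pair of full height is a form of the known two-line representation of the one-species process, see \cite{BZ}.

Two more ingredients come from earlier work. The identities \eqref{eq:exchange} are exchange relations of the kind used in types $A$ and $BC$ in \cite{CGW,CGGW}, where stationarity is also deduced from them. Our fold weights are of the kind appearing in the alcove walk formulas for Macdonald and Koornwinder polynomials of Ram--Yip \cite{RY} and Orr--Shimozono \cite{OS}. The proofs below do not use these polynomials.

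The results have two limitations. The rates are tied to the Kac labels, so Lam's chain with equal rates is covered only in types $A$ and $C$. Also, the open boundary formulas hold for all rates as identities of rational functions, but we obtain nonnegative terms only in the range given in Example \ref{ex:open}. For the TASEP, this means boundary rates not exceeding the bulk rate.

\section{Background}

Let $\Phi$ be a finite irreducible root system, reduced and crystallographic, in a Euclidean space $V$. We write $\alpha_1,\dots,\alpha_r$ for the simple roots, $\omega_i$ for the fundamental weights, and $\rho=\sum_i\omega_i$. The Weyl group $W$ has length function $\ell$ and longest element $w_\circ$.

Fix a dominant root $\ta$. It is either the highest root (the \emph{untwisted} case) or, if $\Phi$ has two root lengths, the highest short root (the \emph{twisted} case). Put $\alpha_0:=-\ta$ and $s_p:=s_{\alpha_p}\in W$ for $0\le p\le r$. Positive integers $m_p$ are defined by
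\begin{equation}\label{eq:marks}
m_0=1,\qquad \sum_{p=0}^r m_p\,\alpha_p^\vee=0 .
\end{equation}
As $\Phi$ and $\ta$ vary, each irreducible affine Weyl group occurs with its Kac labels and with its dual Kac labels.

For $\beta>0$, let $h(\beta)$ be the height of $\beta^\vee$ in the untwisted case, and the height of $\beta$ in the twisted case. The \emph{quantum Bruhat graph} has an edge $w\to ws_\beta$, labeled $\beta$, whenever $\ell(ws_\beta)-\ell(w)$ is $1$ or $1-2h(\beta)$. The twisted graph is the untwisted graph of $\Phi^\vee$, so the next two lemmas apply in both cases.

\begin{lemma}[{\cite{LNSSS1}, \cite[Lemma 2.1]{LL}}]\label{lem:theta}
If $\gamma=w^{-1}\alpha_0>0$, then $\ell(s_0w)=\ell(w)+1-2h(\gamma)$.
\end{lemma}

\begin{lemma}[\cite{BFP}]\label{lem:shell}
Fix a reflection order on the positive roots of a finite Weyl group. From any vertex of the quantum Bruhat graph to any vertex, there is exactly one path with increasing labels.
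\end{lemma}

Let $\widehat V:=V\oplus\R\delta$, with $\delta$ orthogonal to $\widehat V$. For $\mu\in\widehat V$ write $\mu=\ov\mu+\deg(\mu)\delta$, and call $\ov\mu\in V$ the \emph{gradient} of $\mu$. Put $\ha_0:=\alpha_0+\delta$, and $\ha_p:=\alpha_p$ for $p>0$. The corresponding reflections $\hs_p$ generate the affine Weyl group $\widehat W$. The \emph{affine roots} are the vectors $\gamma+jd_\gamma\delta$, where $\gamma\in\Phi$, $j\in\Z$, and $d_\gamma:=\max(1,|\gamma|^2/|\ta|^2)$. Such a root is positive if $j>0$, or if $j=0$ and $\gamma>0$.

The hyperplanes $H_{\beta,l}:=\{y\in V:\inner{y}{\beta^\vee}=l\}$ cut $V$ into \emph{alcoves}. We write $s_{\beta,l}$ for the reflection in $H_{\beta,l}$, and $A_\circ$ for the fundamental alcove. For an alcove $A$ and $\gamma\in\Phi$, let $n_\gamma(A)$ be the ceiling of $\inner{y}{\gamma^\vee}$ for $y\in A$. Thus $n_{-\gamma}(A)=1-n_\gamma(A)$. The reflection orders are the orders in which reduced alcove paths from $-A_\circ$ to $A_\circ$ cross the hyperplanes $H_{\beta,0}$.

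We recall the model of \cite{LL}, with all alcoves negated. Let $\lambda=\sum_i\lambda_i\omega_i$ be a dominant weight. A \emph{$\lambda$-chain} lists the hyperplanes $H_{\beta_j,l_j}$, with $\beta_j>0$, crossed by a reduced alcove path from $-A_\circ$ to $\lambda-A_\circ$. A set of positions $\{j_1<\dots<j_s\}$ is \emph{admissible} if $\beta_{j_1},\dots,\beta_{j_s}$ label a path in the quantum Bruhat graph which starts at $1$. Its \emph{end} is the last vertex of this path, and its \emph{weight} is $s_{\beta_{j_1},l_{j_1}}\cdots s_{\beta_{j_s},l_{j_s}}(\lambda)$. The \emph{lex $\lambda$-chain} is a particular one, along which $l_j/\inner{\lambda}{\beta_j^\vee}$ weakly increases.

\begin{theorem}[\cite{LNSSS2}]\label{thm:KR}
In the untwisted case, the admissible subsets for the lex $\lambda$-chain are in weight-preserving bijection with the tensor product of KR crystals $\bigotimes_{i=1}^r(B^{i,1})^{\otimes\lambda_i}$.
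\end{theorem}

\subsection{Exclusion processes on Weyl groups}

Choose numbers $0\le t_\eta<1$ and $u_\eta\ge0$ which depend only on the $\widehat W$-orbit of the affine root $\eta$. Write $t_p,u_p$ for their values at $\ha_p$. Call the node $p$ \emph{special} if $u_p\ne1-t_p$. We allow a node to be special only if $\inner{\gamma}{\alpha_p^\vee}$ is even for all $\gamma\in\Phi$. Put
\[
\kappa_p:=\frac{2m_p}{1-t_p+u_p}.
\]

\begin{definition}\label{def:chain}
The \emph{exclusion process} is the continuous time Markov chain on $W$ which, for $p=0,\dots,r$, jumps from $w$ to $s_pw$ at rate $\kappa_p$ if $w^{-1}\alpha_p<0$, and at rate $t_p\kappa_p$ if $w^{-1}\alpha_p>0$.
\end{definition}

Every state leads to the identity, so there is a unique stationary distribution $\pi$. For dominant $\lambda$, the map $w\mapsto w\lambda$ projects the process to a Markov chain on $W\lambda$. Thus $\pi$ also describes systems with repeated species. The \emph{velocity} is the vector
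\begin{equation}\label{eq:psi}
\psi:=\sum_{w\,:\,w^{-1}\alpha_0>0}\kappa_0\bigl(\pi(s_0w)-t_0\pi(w)\bigr)\,w^{-1}\alpha_0^\vee .
\end{equation}

\begin{example}\label{ex:lam}
In type $A$ we get the multispecies ASEP on a ring. In any type, the choice $t_p=0$, $u_p=1$ gives \emph{Lam's chain} with rates $\kappa_p=m_p$. The associated \emph{reduced random walk} on $\widehat W$ multiplies by $\hs_p$ at rate $m_p$ whenever this increases the length. By Lam's theorem (\cite{Lam}, see \cite{AALP} for the weighted form), the walk almost surely has a limiting direction, which is that of a vector in $W\psi$.
\end{example}

\begin{example}\label{ex:open}
Take the twisted case in type $B_n$, with $n\ge2$. Then $\alpha_0=-\varepsilon_1$, $\alpha_n=\varepsilon_n$, and $\alpha_p=\varepsilon_p-\varepsilon_{p+1}$ otherwise. We have $(m_0,\dots,m_n)=(1,2,\dots,2,1)$. The free parameters are $t:=t_1=\dots=t_{n-1}$ and $t_0,t_n,u_0,u_n$. Multiply all rates by $(1-t)/2$, and put
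\[
\mathsf a:=\frac{1-t}{1-t_0+u_0},\qquad \mathsf c:=t_0\mathsf a,\qquad
\mathsf b:=\frac{1-t}{1-t_n+u_n},\qquad \mathsf d:=t_n\mathsf b .
\]
In the word $-w\lambda\in\Z^n$, two adjacent entries are exchanged at rate $1$ if the left one is larger, and at rate $t$ otherwise. The first entry turns from negative to positive at rate $\mathsf a$, and back at rate $\mathsf c$. The last entry turns from positive to negative at rate $\mathsf b$, and back at rate $\mathsf d$. This is the multispecies ASEP with open boundaries \cite{CGGW}. Our inequalities on the parameters say that $0\le\mathsf c<\mathsf a\le\mathsf c+1-t$ and $0\le\mathsf d<\mathsf b\le\mathsf d+1-t$.
\end{example}

\section{The stationary distribution}

This section introduces weighted foldings and expresses $\pi$ and $\psi$ through them.

\subsection{Inner $\lambda$-chains and labeled foldings}

Fix a strictly dominant weight $\lambda$ such that $\inner{w\lambda}{\alpha_p^\vee}$ is even for all $w\in W$ and all special $p$. One can always take $2\rho$, and one can take $\rho$ if no node is special. An \emph{inner $\lambda$-chain} is the sequence $\Gamma=((\beta_1,l_1),\dots,(\beta_m,l_m))$ of the hyperplanes crossed by a reduced alcove path from $A_\circ$ to $\lambda-A_\circ$. It consists of the pairs $(\beta,l)$ with $\beta>0$ and $0<l<\inner{\lambda}{\beta^\vee}$. Its $j$th step raises $n_{\beta_j}$ from $l_j$ to $l_j+1$.

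Let $w\in W$, and let $\eta$ be a positive affine root with $w^{-1}\ov\eta>0$. Let $P(w,\eta)$ be the set of pairs $\{\zeta,\zeta'\}$ of distinct positive affine roots such that
\[
\zeta'=-s_\eta\zeta,\qquad w^{-1}\ov\zeta>0,\qquad w^{-1}\ov{\zeta'}>0 .
\]
This set is finite, since $\zeta$ is an inversion of $s_\eta$. Note that $t_\zeta=t_{\zeta'}$. For $l\in\Z$ define
\[
c_l(w,\eta):=e_l(\eta)\prod_{\{\zeta,\zeta'\}\in P(w,\eta)}t_\zeta,\qquad\text{where}\quad
e_l(\eta):=\begin{cases}1-t_\eta&\text{if $l$ is even,}\\ u_\eta&\text{if $l$ is odd.}\end{cases}
\]

\begin{definition}
A \emph{labeled folding} $\mathbf f$ of $\Gamma$ consists of an element $v_0\in W$, positions $j_1<\dots<j_s$, and positive affine roots $\eta_1,\dots,\eta_s$ with $\ov{\eta_i}=v_{i-1}\beta_{j_i}$, where $v_i:=v_{i-1}s_{\beta_{j_i}}$. Its \emph{end} is $v_s$. Its \emph{mass} and \emph{weight} are
\[
\mass(\mathbf f):=\prod_{i=1}^s c_{l_{j_i}}(v_{i-1},\eta_i),\qquad
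\mu(\mathbf f):=v_s\lambda+\sum_{i=1}^s l_{j_i}\eta_i\in\widehat V .
\]
\end{definition}

The gradient of $\mu(\mathbf f)$ is $v_0s_{\beta_{j_1},l_{j_1}}\cdots s_{\beta_{j_s},l_{j_s}}(\lambda)$. Its degree plays the role of the height statistic of \cite{LL}.

\begin{proposition}\label{prop:count}
Let $\beta>0$, and suppose that $\eta=w\beta+jd_\beta\delta$ is positive. Then
\[
2|P(w,\eta)|+1=\ell(ws_\beta)-\ell(w)+2jh(\beta).
\]
In particular, $P(w,\eta)$ is empty if and only if $w\to ws_\beta$ is an edge of the quantum Bruhat graph and $j$ is as small as possible.
\end{proposition}

\begin{proof}
Rescaling $\delta$ and each affine root by positive factors turns the twisted case into the untwisted case for $\Phi^\vee$. So we assume that we are in the untwisted case. For $y\in\widehat W$ with image $\ov y\in W$, put $L(y):=\ell(\ov y)-2\deg(y\rho)$. Then $L(\hs_py)-L(y)=\sgn(\ov y^{\,-1}\alpha_p)$; for $p=0$ this is Lemma \ref{lem:theta}. Summing along a reduced word for $s_\eta$ gives
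\[
\ell(ws_\beta)-\ell(w)+2jh(\beta)=L(s_\eta w)-L(w)=\sum_{\zeta>0,\ s_\eta\zeta<0}\sgn(w^{-1}\ov\zeta).
\]
The term $\zeta=\eta$ equals $1$. The other terms come in pairs $\{\zeta,-s_\eta\zeta\}$ whose sum is a positive multiple of $\eta$. Such a pair contributes $2$ if it lies in $P(w,\eta)$, and $0$ otherwise. For the last assertion, note that the smallest $j$ is $0$ if $w\beta>0$ and $1$ if $w\beta<0$, and that $|P(w,\eta)|$ strictly increases with $j$.
\end{proof}

It follows that $c_l(w,\eta)$ decays geometrically in $j$, so all the sums below converge. We put
\[
\ov c_l(w,\beta):=\sum_{\eta>0,\ \ov\eta=w\beta}c_l(w,\eta).
\]
If $t_p=t$ and $u_p=1-t$ for all $p$, then $\ov c_l(w,\beta)=(1-t)t^N/(1-t^{h(\beta)})$, where $N$ is the value of $|P(w,\eta)|$ for the smallest $j$.

\subsection{Stationary probabilities and velocity}

Let $\Psi_\Gamma(w)$ be the total mass of the labeled foldings with end $w$, and let $Z_\Gamma:=\sum_w\Psi_\Gamma(w)$. Summing over the labels first, we get the finite sum
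\begin{equation}\label{eq:finite}
\Psi_\Gamma(w)=\sum_{j_1<\dots<j_s}\ \prod_{i=1}^s\ov c_{l_{j_i}}\bigl(ws_{\beta_{j_s}}\cdots s_{\beta_{j_i}},\,\beta_{j_i}\bigr).
\end{equation}
The proofs of the next two theorems occupy Section \ref{sec:proofs}.

\begin{theorem}\label{thm:main}
For every inner $\lambda$-chain $\Gamma$, we have $\pi(w)=\Psi_\Gamma(w)/Z_\Gamma$.
\end{theorem}

\begin{theorem}\label{thm:velocity}
For every inner $\lambda$-chain $\Gamma$, we have
\[
\inner{\lambda}{\psi}=\frac1{2Z_\Gamma}\sum_{\mathbf f}\mass(\mathbf f)\,\inner{\mu(\mathbf f)}{\ta^\vee}^2 .
\]
\end{theorem}

Both sides in Theorem \ref{thm:main} are rational functions of the parameters. Hence that identity extends beyond the range $0\le t_p<1$, $u_p\ge0$, but its terms may then be negative.

\begin{example}
In type $A_2$, the inner $\rho$-chain is the single pair $(\ta,1)$, and $h(\ta)=2$. We find $\Psi_\Gamma(w)=1+\frac1{1+t}$ for the even permutations, and $\Psi_\Gamma(w)=1+\frac t{1+t}$ for the odd ones. So the probabilities are in the ratio $(2+t):(1+2t)$, and $Z_\Gamma=9$. The six unfolded paths have the roots as weights, while the other weights have gradient $0$. Thus $\inner{\rho}{\psi}=12/18=2/3$.
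\end{example}

\subsection{Proofs}\label{sec:proofs}

We begin with a weighted form of the diamond property \cite[Lemmas 2.2 and 2.3]{LL}.

\begin{lemma}\label{lem:diamond}
Assume that $w^{-1}\alpha_p>0$. Then $c_l(w,\ha_p)=e_l(\ha_p)$. If $\eta\ne\ha_p$ is a positive affine root and $\beta:=w^{-1}\ov\eta>0$, then
\[
c_l(w,\eta)=\begin{cases}c_l(s_pw,\hs_p\eta)&\text{if }(ws_\beta)^{-1}\alpha_p>0,\\ t_p\,c_l(s_pw,\hs_p\eta)&\text{if }(ws_\beta)^{-1}\alpha_p<0.\end{cases}
\]
\end{lemma}

\begin{proof}
The reflection $\hs_p$ permutes the positive affine roots other than $\ha_p$. This gives the first claim. It also gives a bijection between those pairs in $P(w,\eta)$ and in $P(s_pw,\hs_p\eta)$ which do not contain $\ha_p$. No pair in the second set contains $\ha_p$, because $(s_pw)^{-1}\alpha_p<0$.

In the first set, the only candidate is $\{\ha_p,\zeta'\}$, where $\zeta'=\inner{\alpha_p}{\ov\eta^{\,\vee}}\eta-\ha_p$. We have $w^{-1}\ov{\zeta'}=-(ws_\beta)^{-1}\alpha_p$, so this pair is absent in the first case. In the second case, $\inner{\alpha_p}{\ov\eta^{\,\vee}}\beta=w^{-1}\alpha_p+w^{-1}\ov{\zeta'}$ is a sum of positive roots, so $\inner{\alpha_p}{\ov\eta^{\,\vee}}>0$. Then some simple root other than $\ha_p$ has a positive coefficient in $\zeta'$. Hence $\zeta'$ is positive and different from $\ha_p$, and the pair is present.
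\end{proof}

For $\mu\in\widehat V$, let $x^\mu$ be the function $\xi\mapsto e^{\xi(\mu)}$ on $\widehat V^*$, and put $q:=x^\delta$. We work with germs of analytic functions at $\xi=0$, and write $f|_0$ for the value at this point.

Fix $p$, and abbreviate $t:=t_p$, $u:=u_p$, $z:=x^{\ha_p/2}$. Let $R$ be the ring of $\hs_p$-invariant germs. For $i\in\{0,1\}$, let $M_i$ be the $R$-span of the pairs $\mathbf a_i$ and $\mathbf b_i$, where
\[
\mathbf a_0:=(1,\,t),\quad \mathbf b_0:=(z^2,\,z^{-2}+u),\qquad
\mathbf a_1:=(z,\,z^{-1}),\quad \mathbf b_1:=(z^{-1}+uz,\,tz).
\]
The index of $M_i$ is read modulo $2$. Define $R$-linear maps
\[
X(f,g):=(zg,\,tz^{-1}f),\qquad Y_l(f,g):=\bigl(zf,\,z^{-1}(g+e_l(\ha_p)f)\bigr).
\]

\begin{lemma}\label{lem:rankone}
{\rm (1)} The maps $X$ and $Y_l$ send $M_l$ into $M_{l+1}$.

{\rm (2)} If $p$ is not special, then $M_0=M_1$.

{\rm (3)} Every $(f,g)\in M_0$ satisfies
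\begin{equation}\label{eq:exchange}
\hs_p(f+g)=f+g,\qquad (z^{-2}+u-tz^2)(f-\hs_pf)=(z^2-z^{-2})(g-tf).
\end{equation}
\end{lemma}

\begin{proof}
Part (1) follows from
\begin{gather*}
X\mathbf a_0=t\mathbf a_1,\qquad X\mathbf b_0=\mathbf b_1,\qquad X\mathbf a_1=\mathbf a_0,\qquad X\mathbf b_1=t\mathbf b_0,\\
Y_0\mathbf a_0=\mathbf a_1,\quad Y_0\mathbf b_0=(z^2+z^{-2}+u)\mathbf a_1-\mathbf b_1,\quad Y_1\mathbf a_1=\mathbf b_0,\quad Y_1\mathbf b_1=\mathbf a_0+u\mathbf b_0 .
\end{gather*}
If $u=1-t$, then $\mathbf b_0=(z+z^{-1})\mathbf a_1-\mathbf a_0$ and $\mathbf b_1=(z+z^{-1})\mathbf a_0-t\mathbf a_1$. Since $z+z^{-1}$ is a unit of $R$, both modules are spanned by $\mathbf a_0$ and $\mathbf a_1$. Finally, the identities \eqref{eq:exchange} are $R$-linear, and they hold for $\mathbf a_0$ and $\mathbf b_0$.
\end{proof}

Call a family of germs $(G_w)_{w\in W}$ \emph{$p$-compatible} with an alcove $A$ if
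\[
(z^dG_w,\,z^{-d}G_{s_pw})\in M_d\qquad\text{whenever }\gamma=w^{-1}\alpha_p>0\text{ and }d=n_\gamma(A).
\]

\begin{proposition}\label{prop:step}
Let $A$ and $A'$ be adjacent alcoves with $n_\beta(A)=l$ and $n_\beta(A')=l+1$, where $\beta>0$. If $(G_w)$ is $p$-compatible with $A$, then the family
\begin{equation}\label{eq:step}
G'_w:=G_w+\sum_{\eta>0,\ \ov\eta=-w\beta}c_l(ws_\beta,\eta)\,x^{l\eta}\,G_{ws_\beta}
\end{equation}
is $p$-compatible with $A'$.
\end{proposition}

\begin{proof}
Let $\gamma=w^{-1}\alpha_p>0$ and $d=n_\gamma(A')$. Put $v:=ws_\beta$, $\gamma^*:=v^{-1}\alpha_p=s_\beta\gamma$, and $d^*:=n_{\gamma^*}(A)$. Since $A=s_{\beta,l}(A')$, we have $d^*=d-l\inner{\beta}{\gamma^\vee}$. If $p$ is special, then $\inner{\beta}{\gamma^\vee}$ is even. Together with Lemma \ref{lem:rankone}~(2), this shows that $M_{d^*}=M_d$ in all cases. We will split $(z^dG'_w,z^{-d}G'_{s_pw})$ into elements of this module.

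No label $\eta$ occurring in $G'_w$ equals $\ha_p$, because $\gamma>0$. The labels occurring in $G'_{s_pw}$ are the corresponding roots $\hs_p\eta$, together with $\ha_p$ if $\gamma=\beta$. As $\inner{\eta}{\alpha_p^\vee}=-\inner{\beta}{\gamma^\vee}$, the labels $\eta$ and $\hs_p\eta$ contribute
\begin{equation}\label{eq:contribution}
x^{\nu}\Bigl(c_l(v,\eta)\,z^{d^*}G_v,\ \ c_l(s_pv,\hs_p\eta)\,z^{-d^*}G_{s_pv}\Bigr),
\end{equation}
where $\nu=\frac l2(\eta+\hs_p\eta)$, so that $x^\nu\in R$.

If $\gamma^*>0$, apply Lemma \ref{lem:diamond} to $v$ and $\eta$. The two coefficients in \eqref{eq:contribution} are equal, so we have a multiple of $(z^{d^*}G_v,z^{-d^*}G_{s_pv})\in M_{d^*}$.

If $\gamma^*<0$, apply the lemma to $s_pv$ and $\hs_p\eta$. The second coefficient is $t$ times the first one, so we have a multiple of $X(z^{1-d^*}G_{s_pv},z^{d^*-1}G_v)$. The argument of $X$ lies in $M_{1-d^*}$, because $n_{-\gamma^*}(A)=1-d^*$. Hence its image lies in $M_{d^*}$.

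In either case, the sum of \eqref{eq:contribution} over $\eta$ is a single element of $M_d$ multiplied by a convergent series in $R$.

If $\gamma\ne\beta$, what remains is $(z^dG_w,z^{-d}G_{s_pw})$, which lies in $M_d$ because $d=n_\gamma(A)$. If $\gamma=\beta$, then $d=l+1$ and $s_pv=w$, and what remains is
\[
\Bigl(z^{l+1}G_w,\ z^{-l-1}\bigl(G_{s_pw}+e_l(\ha_p)z^{2l}G_w\bigr)\Bigr)=Y_l(z^lG_w,\,z^{-l}G_{s_pw})\in M_{l+1}.\qedhere
\]
\end{proof}

\begin{remark}
This proof is the generating function version of the construction of the crystal operator $f_p$ in \cite[Section 3]{LL}. Matching $\eta$ with $\hs_p\eta$ corresponds to reflecting a stretch of a path in the quantum Bruhat graph by $s_p$. The unmatched label $\ha_p$ corresponds to the folding position which $f_p$ creates.
\end{remark}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
The family $G_w=1$ is $p$-compatible with $A_\circ$ for every $p$, since $\mathbf a_1\in M_1$. Apply \eqref{eq:step} for the successive terms of $\Gamma$. The resulting family $(G_w)$ satisfies
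\[
F_w:=x^{w\lambda}G_w=\sum_{\mathbf f\text{ with end }w}\mass(\mathbf f)\,x^{\mu(\mathbf f)},
\]
and it is $p$-compatible with $\lambda-A_\circ$ by Proposition \ref{prop:step}. If $\gamma=w^{-1}\alpha_p>0$, then $d:=n_\gamma(\lambda-A_\circ)$ equals $\inner{w\lambda}{\alpha_p^\vee}$. We have $M_d=M_0$, by the assumption on $\lambda$ and Lemma \ref{lem:rankone}~(2). Multiplying by $x^{w\lambda}z^{-d}\in R$, we obtain
\begin{equation}\label{eq:final}
\bigl(F_w,\ q^{-d\deg\ha_p}F_{s_pw}\bigr)\in M_0 .
\end{equation}

Let $\partial_p$ be the derivation with $\partial_px^\mu=\inner{\mu}{\alpha_p^\vee}x^\mu$. It kills $q$ and anticommutes with $\hs_p$. Apply it to the identities \eqref{eq:exchange} for the pair \eqref{eq:final}, and evaluate at $0$. As $F_w|_0=\Psi_\Gamma(w)$, we get
\begin{equation}\label{eq:flow}
m_p\,\partial_pF_w|_0=-m_p\,\partial_pF_{s_pw}|_0=\kappa_p\bigl(\Psi_\Gamma(s_pw)-t_p\Psi_\Gamma(w)\bigr).
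\end{equation}
So for every $v\in W$, whatever the sign of $v^{-1}\alpha_p$, the net flow of the measure $\Psi_\Gamma$ into $v$ along the jumps of color $p$ is $m_p\partial_pF_v|_0$. These flows add up to zero, because $\sum_pm_p\partial_p=0$ by \eqref{eq:marks}. Thus $\Psi_\Gamma$ is stationary. It is positive, since the unfolded paths have mass $1$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:velocity}}]
Let $F:=\sum_wF_w$, and let $D$ be the derivation with $Dx^\mu=\deg(\mu)x^\mu$. For $p\ne0$, the germ $F$ is $\hs_p$-invariant by \eqref{eq:exchange} and \eqref{eq:final}, and $D$ commutes with $\hs_p$. Hence $\partial_pDF|_0=0$. By \eqref{eq:marks}, we also have $\partial_0DF|_0=0$.

The derivation $D':=D-\frac12\partial_0$ commutes with $\hs_0$. Let $w^{-1}\alpha_0>0$ and $d=\inner{w\lambda}{\alpha_0^\vee}$. The germ $F_w+q^{-d}F_{s_0w}$ is $\hs_0$-invariant, so \eqref{eq:flow} gives
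\[
0=\partial_0D'(F_w+q^{-d}F_{s_0w})|_0=\partial_0D'(F_w+F_{s_0w})|_0+d\,\partial_0F_w|_0 .
\]
Summing over these $w$, we find
\[
\tfrac12\,\partial_0^2F|_0=\sum_{w\,:\,w^{-1}\alpha_0>0}\inner{\lambda}{w^{-1}\alpha_0^\vee}\,\partial_0F_w|_0 .
\]
By \eqref{eq:flow}, \eqref{eq:psi}, and Theorem \ref{thm:main}, the right side is $Z_\Gamma\inner{\lambda}{\psi}$.
\end{proof}

\subsection{Main application}

We now consider Lam's chain and the reduced random walk of Example \ref{ex:lam}.

\begin{theorem}\label{thm:lam}
Let $t_p=0$ and $u_p=1$ for all $p$.

{\rm (1)} For every $w\in W$, the ratio $\pi(w)/\pi(w_\circ)$ is a positive integer.

{\rm (2)} In the untwisted case, this integer is the number of admissible subsets for the lex $\rho$-chain with end $w$. Moreover, $\pi(w_\circ)^{-1}=\prod_{i=1}^r|B^{i,1}|$.

{\rm (3)} In the untwisted case, we have
\[
\psi=\sum_{i=1}^r\frac{I(B^{i,1})}{|B^{i,1}|}\,\alpha_i^\vee,
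\]
where $I(B):=\frac12\sum_{b\in B}\inner{\mathrm{wt}(b)}{\ta^\vee}^2$ is the Dynkin index.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:count}, a labeled folding has nonzero mass exactly when $v_0\to\dots\to v_s$ is a path in the quantum Bruhat graph and all the labels have minimal degree. Its mass is then $1$. Take $\lambda=\rho$, so that no $\beta_j$ is simple. Every edge into $w_\circ$ is labeled by a simple root. Hence $\Psi_\Gamma(w_\circ)=1$, and (1) follows from Theorem \ref{thm:main}.

For strictly dominant $\lambda$, the lex $\lambda$-chain consists of the hyperplanes $H_{\beta,0}$ in a reflection order, followed by an inner $\lambda$-chain $\Gamma$. By Lemma \ref{lem:shell}, the first part supports exactly one path from $1$ to each $v_0$. So the admissible subsets correspond bijectively to the labeled foldings of $\Gamma$ of mass $1$. Ends are preserved, and the weight of an admissible subset is the gradient of $\mu(\mathbf f)$. Now Theorem \ref{thm:KR} gives (2).

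The weights of each $B^{i,1}$ have mean zero, so $I(B)/|B|$ is additive under tensor products. Theorems \ref{thm:KR} and \ref{thm:velocity} then give $\inner{\lambda}{\psi}=\sum_i\lambda_iI(B^{i,1})/|B^{i,1}|$ for all strictly dominant $\lambda$. This proves (3).
\end{proof}

\begin{example}
The classical decompositions of the $B^{i,1}$ are listed in \cite{HKOTY}. In type $C_n$ these crystals are classically irreducible, and $\psi$ is proportional to $(2n+1,2n-1,\dots,3)$, in agreement with \cite{AALP}. For three exceptional types, the coefficients of $\alpha_1^\vee,\dots,\alpha_r^\vee$ in Bourbaki's numbering are
\[
G_2:\ \tfrac27,\ \tfrac8{15};\qquad
F_4:\ \tfrac{18}{53},\ \tfrac{1080}{1703},\ \tfrac{132}{299},\ \tfrac6{26};\qquad
E_6:\ \tfrac6{27},\ \tfrac{24}{79},\ \tfrac{156}{378},\ \tfrac{2148}{3732},\ \tfrac{156}{378},\ \tfrac6{27}.
\]
The denominators shown are the numbers $|B^{i,1}|$. Thus in type $E_6$, unlike type $A$, the vector $\psi$ is not parallel to $\rho$.
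\end{example}

\section{The exclusion process with open boundaries}

From now on we are in the setting of Example \ref{ex:open}. Put $\ov\imath:=2n+1-i$ and $\varepsilon_{\ov\imath}:=-\varepsilon_i$. Arrange the \emph{sites} $1,\dots,n,\ov n,\dots,\ov1$ clockwise on a circle. We view $w\in W$ as a permutation of the sites by $w\varepsilon_i=\varepsilon_{w(i)}$, and call $i$ the \emph{label} of the site $w(i)$.

A \emph{bond} is a pair $(a,b)$ of clockwise consecutive sites. It is a \emph{$p$-bond} if $\varepsilon_a-\varepsilon_b$ is a positive multiple of $\alpha_p$. There are two $p$-bonds for $0<p<n$. The $0$-bond $(\ov1,1)$ and the $n$-bond $(n,\ov n)$ are the \emph{boundary bonds}. For a $p$-bond $(a,b)$, the condition $w^{-1}\alpha_p>0$ says that $a$ has a smaller label than $b$.

\subsection{The partially asymmetric case}

We may use $\lambda=(n,n-1,\dots,1)$ in Theorem \ref{thm:main}. The factors in \eqref{eq:finite} are as follows.

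\begin{proposition}\label{prop:open}
Let $i\le n$ and $i<j\le\ov\imath$. Consider the clockwise arc from $w(i)$ to $w(j)$. Let $N$ be the number of its sites whose label lies strictly between $i$ and $j$ and differs from $\ov\jmath$. Let $T$ be the product of the $t_p$ over the boundary bonds of the arc.

{\rm (1)} If $j\le n$, then $\ov c_l(w,\varepsilon_i-\varepsilon_j)=\dfrac{(1-t)\,t^N}{1-t^{j-i}}$.

{\rm (2)} If $n<j<\ov\imath$, then $\ov c_l(w,\varepsilon_i-\varepsilon_j)=\dfrac{(1-t)\,t^N\,T}{1-t_0t_nt^{j-i-1}}$.

{\rm (3)} If $j=\ov\imath$, and the boundary bond of the arc is the $p$-bond, then
\[
\ov c_l(w,\varepsilon_i)=t^{N/2}\,\frac{e_l(\ha_p)+t_pt^{n-i}e_l(\ha_{n-p})}{1-t_0t_nt^{2(n-i)}} .
\]
\end{proposition}

\begin{proof}
Unroll the circle to $\Z$, and set $\he_{a+2nk}:=\varepsilon_a-2k\delta$ for $1\le a\le2n$. Let $a:=w(i)$, and let $b>a$ run over the lifts of $w(j)$. The roots $\eta$ in the sum defining $\ov c_l$ are $\he_a-\he_b$ in cases (1) and (2), and $\frac12(\he_a-\he_b)$ in case (3). Congruences below are modulo $2n$.

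In cases (1) and (2), the pairs $\{\zeta,-s_\eta\zeta\}$ of distinct positive roots are of three kinds.
\begin{itemize}
\item Each $c$ with $a<c<b$ and $c\not\equiv a,\ov a,b,\ov b$ gives the pair $\{\he_a-\he_c,\he_c-\he_b\}$. It lies in $P(w,\eta)$ exactly when the label of $c$ is between $i$ and $j$.
\item Each $c\equiv b$ with $a<c<b$ gives a pair containing $\he_a-\he_c$. Both its gradients are $\ov\eta$, so it lies in $P(w,\eta)$.
\item Each boundary bond between $a$ and $b$ gives a pair of short roots with gradients $\varepsilon_{w(i)}$ and $-\varepsilon_{w(j)}$, in the orbit of the corresponding $\ha_p$. It lies in $P(w,\eta)$ exactly when $j>n$.
\end{itemize}
The smallest $b$ gives the stated numerator. Each further turn multiplies it by $t^{j-i}$ in case (1), and by $t_0t_nt^{j-i-1}$ in case (2).

In case (3), the midpoint of $[a,b]$ is a boundary bond, and it determines the orbit of $\eta$. The pairs correspond to the sites $c\not\equiv a,\ov a$ and to the boundary bonds lying strictly between $a$ and the midpoint. A site contributes a factor $t$ exactly when its label is between $i$ and $\ov\imath$. A bond always contributes its parameter. There are $n-i$ contributing sites between consecutive boundary bonds, so summing over the midpoints gives the formula.
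\end{proof}

\subsection{The totally asymmetric case}

Let $t=t_0=t_n=0$, so that $u_0=\mathsf a^{-1}-1$, $u_n=\mathsf b^{-1}-1$, and $u_p=1$ otherwise. A \emph{column} of height $k$ is a set $C$ of $k$ sites containing no pair $\{a,\ov a\}$. Its \emph{support} is $C\cup\ov C$. The map $C\mapsto\sum_{a\in C}\varepsilon_a$ identifies these columns with the $W$-orbit of $\varpi_k:=\varepsilon_1+\dots+\varepsilon_k$.

Suppose that particles $1,\dots,j$ stand on distinct sites, and that $j\le|C'|$. To \emph{send them into $C'$} means the following. Each particle in turn, starting with particle $1$, travels clockwise until it stands on a site of $C'$ not taken by an earlier particle. It does not move if it starts on such a site. This is the rule of \cite{FM}; it is also the rule for reordering columns in \cite{Len}.

Suppose that the starting sites form a column $C$ with $|C|=|C'|$. The \emph{flux} through a bond is the number of particles crossing it. It depends only on $C$ and $C'$. Indeed, these sets determine the differences of consecutive fluxes, and no particle leaves the site which is taken last.

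\begin{definition}
A pair $(C,C')$ of columns of height $k$ is a \emph{double column} if $C$ and $C'$ have the same support, and every bond with an endpoint outside this support has flux $0$. In this case $\mass(C,C'):=u_0^{\,i}u_n^{\,j}$, where $i$ and $j$ are the fluxes through the $0$-bond and the $n$-bond. All other pairs have mass $0$.

An \emph{open multiline queue} is a sequence of double columns $(C_k,C'_k)$ of heights $k=1,\dots,n$. Its mass is the product of their masses. Its \emph{output} $w\in W$ is obtained as follows. For $k=1,\dots,n$, send particles $1,\dots,k-1$ into $C_k$, place particle $k$ on the remaining site of $C_k$, and then send all $k$ particles into $C'_k$. The final site of particle $i$ is $w(i)$.
\end{definition}

\begin{theorem}\label{thm:queue}
The stationary probability $\pi(w)$ of the multispecies TASEP with open boundaries is proportional to the total mass of the open multiline queues with output $w$. Equivalently, $\pi$ is the law of the output when the $n$ double columns are chosen independently, with probabilities proportional to their masses.
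\end{theorem}

\begin{example}
Let $n=2$, $w(1)=1$, and $w(2)=\ov2$. The double columns with $C'_1=\{1\},\{2\},\{\ov2\},\{\ov1\}$ have total masses $1+u_0$, $1$, $1+u_2$, $1$. We need $C'_2=\{1,\ov2\}$. The four choices $C_2=\{1,\ov2\},\{1,2\},\{\ov2,\ov1\},\{2,\ov1\}$ contribute
\[
(2+u_0)+u_2(3+u_0+u_2)+u_0+u_0u_2(2+u_2)=(1+u_0)(1+u_2)(2+u_2).
\]
\end{example}

To prove the theorem, we lengthen an inner chain by one weight $\varpi:=\varpi_k$ at a time. We then show that the added part and the queueing rule obey the same recursion.

Let $\lambda\in\Z^n$ be strictly dominant, and let $y$ be a small generic strictly dominant vector. The segment from $\lambda-y$ to $\lambda+\varpi-y$ extends any inner $\lambda$-chain $\Gamma$ to an inner $(\lambda+\varpi)$-chain $\Gamma'$. It crosses two groups of hyperplanes:
\begin{itemize}
\item first, those through $\nu_1:=\lambda$ with $\inner{\varpi}{\beta^\vee}>0$;
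\item then, those through $\nu_2:=\lambda+\varpi/2$ with $\inner{\varpi}{\beta^\vee}=2$.
\end{itemize}
Within each group, the roots are ordered by $\inner{y}{\beta^\vee}/\inner{\varpi}{\beta^\vee}$. For $i=1,2$, let $K_i(w,v)$ be the total mass of the labeled foldings of the $i$th group with $v_0=w$ and end $v$. As row vectors,
\begin{equation}\label{eq:transfer}
\Psi_{\Gamma'}=\Psi_\Gamma K_1K_2 .
\end{equation}

\begin{lemma}\label{lem:K}
{\rm (1)} If $v\varpi=w\varpi$, then $K_i(w,v)$ is $1$ for $v=w$, and $0$ otherwise.

{\rm (2)} If $w^{-1}\alpha_p>0$ and $\inner{v\varpi}{\alpha_p^\vee}>0$, then
\begin{equation}\label{eq:recursion}
K_i(s_pw,s_pv)=K_i(w,v),\qquad K_i(w,s_pv)=\chi_i\,K_i(w,v).
\end{equation}
Here $\chi_1=1$, while $\chi_2=u_p$ if $\inner{v\varpi}{\alpha_p^\vee}=2$, and $\chi_2=0$ if $\inner{v\varpi}{\alpha_p^\vee}=1$.
\end{lemma}

\begin{proof}
(1) The order of the first group extends to a reflection order, by appending the positive roots orthogonal to $\varpi$. By Proposition \ref{prop:count}, a folding of nonzero mass gives an increasing path from $w$ to $v$ with no label orthogonal to $\varpi$. Lemma \ref{lem:shell} for the stabilizer of $\varpi$ gives an increasing path from $w$ to $v$ with all labels orthogonal to $\varpi$. By the same lemma for $W$, the two paths coincide, so they are empty.

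(2) Let $\nu:=\nu_i$, $\gamma:=w^{-1}\alpha_p$, and $\gamma':=v^{-1}\alpha_p$. In the first group, the short roots occur with even $l$. So for $i=1$ we may set $u_0=u_n=1$, and then no node is special. The reflections in the second group are signed permutations of $\varepsilon_1,\dots,\varepsilon_k$. So for $i=2$ we may assume that such a permutation maps $\gamma$ to $\pm\gamma'$, since otherwise all the terms in \eqref{eq:recursion} vanish. Two cases remain.
\begin{itemize}
\item The numbers $\inner{\nu}{\gamma^\vee}$ and $\inner{\nu}{\gamma'^\vee}$ are integers, and they are odd if $p$ is special. We put $e:=1$.
\item Both numbers lie in $\frac12+\Z$. This happens exactly when $i=2$ and $\inner{v\varpi}{\alpha_p^\vee}=1$, and then $u_p=1$. We put $e:=\frac12$.
\end{itemize}
Before the group is crossed, we have $n_\gamma=\inner{\nu}{\gamma^\vee}+1-e$. Afterwards, we have $n_{\gamma'}=\inner{\nu}{\gamma'^\vee}+e$.

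Restrict all germs to the $\hs_p$-stable hyperplane $q=1$, where Proposition \ref{prop:step} holds with the same proof. Write $G_{w'}=x^{-w'\nu}E_{w'}$ for $w'\in W$. All the hyperplanes of the group contain $\nu$, so the steps \eqref{eq:step} replace the row vector $E$ by $EK_i$. Take $E_w=z^e$ and $E_{s_pw}=z^{-e}$, with all other entries $0$. This family is $p$-compatible with the initial alcove, as its only nonzero pair is an $R$-multiple of $\mathbf a_1$. Proposition \ref{prop:step} now gives
\[
\Bigl(z^{2e}K_i(w,v)+K_i(s_pw,v),\ \ K_i(w,s_pv)+z^{-2e}K_i(s_pw,s_pv)\Bigr)\in M_0 .
\]
By \eqref{eq:exchange}, the second entry equals $(z^{-2}+u_p)K_i(w,v)$ if $e=1$, and $z^{-1}K_i(w,v)$ if $e=\frac12$. Comparing coefficients gives \eqref{eq:recursion}.
\end{proof}

Write $w[k]:=(w(1),\dots,w(k))$, and let $C(w)$ be the column formed by these sites. Let $\mathbf s$ be an ordering of a column $C$ of height $k$. Put $L_1(w,\mathbf s):=1$ if particles sent from $w[k]$ into $C$ arrive at $\mathbf s$, and $L_1(w,\mathbf s):=0$ otherwise. Put $L_2(w,\mathbf s):=\mass(C(w),C)\,L_1(w,\mathbf s)$.

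\begin{lemma}\label{lem:L}
The functions $L_i$ satisfy \eqref{eq:recursion}, with $\mathbf s$ in place of $v$, and with the vector $\sigma$ of the column $C$ in place of $v\varpi$.
\end{lemma}

\begin{proof}
Let $(a,b)$ be a $p$-bond. The condition $\inner{\sigma}{\alpha_p^\vee}>0$ gives $b\notin C$. The condition $w^{-1}\alpha_p>0$ gives the following property of $w[k]$:
\begin{equation}\label{eq:sorted}
\text{if a particle starts at $b$, then an earlier particle starts at $a$.}
\end{equation}
We compare three runs of the rule: (I) from $w[k]$ into $C$; (II) from $w[k]$ into $s_pC$; (III) from $(s_pw)[k]$ into $s_pC$.

Contract each $p$-bond to one site. All three runs then become the same run on the contracted circle. The only possible discrepancy is that, in (I), a particle starting at $b$ has already passed $a$; but by \eqref{eq:sorted}, the site $a$ is not available to it anyway. So the outcomes of (II) and (III) are obtained from that of (I) by applying $s_p$, which proves the claim for $L_1$. Moreover, the three runs have the same flux through each bond which is not a $p$-bond. It remains to compare their masses.

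Suppose that $\inner{\sigma}{\alpha_p^\vee}=2$. The endpoints of the $p$-bonds lie in the support of $C$. So the conditions for a double column are the same in all three runs, and we may assume that they hold. If $0<p<n$, the three masses are equal. If $p\in\{0,n\}$, then $C(w)$ contains $a$ and not $b$, by \eqref{eq:sorted}. The flux through $(a,b)$ equals the flux through the preceding bond in (I) and (III), and exceeds it by $1$ in (II). This gives the factor $u_p$.

Suppose that $\inner{\sigma}{\alpha_p^\vee}=1$. Write the $p$-bonds as $(a,b)$ and $(\ov b,\ov a)$, where $a\in C$ and $b,\ov b$ are outside the support of $C$. If $C(w)$ has the same support as $s_pC$, then $\ov b\in C(w)$ by \eqref{eq:sorted}. In (II), the particle at $\ov b$ then moves to $\ov a$, which is outside the support. Hence (II) has mass $0$.

The support conditions in (I) and (III) are equivalent. When they hold, \eqref{eq:sorted} shows that $a$ is the only one of the sites $a,b,\ov b,\ov a$ in $C(w)$. So in both runs, each of these four sites is a starting site exactly when it is a target. Therefore each $p$-bond has the same flux as its two neighbors, and (I) and (III) have the same mass.
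\end{proof}

\begin{proposition}\label{prop:KL}
For $i=1,2$, we have $\sum_{v\,:\,v[k]=\mathbf s}K_i(w,v)=L_i(w,\mathbf s)$.
\end{proposition}

\begin{proof}
Let $\Delta(w,\mathbf s)$ be the difference of the two sides. Put $\mu:=w\varpi$, and let $\sigma$ be the vector of the column of $\mathbf s$. By Lemmas \ref{lem:K} and \ref{lem:L}, the function $\Delta$ satisfies \eqref{eq:recursion}. It vanishes if $\mu=\sigma$, by Lemma \ref{lem:K}~(1), since then no particle moves.

Suppose that $\Delta(w,\mathbf s)\ne0$, with $|\mu-\sigma|$ as small as possible. Let $\inner{\sigma}{\alpha_p}<0$. By \eqref{eq:recursion}, we have $\Delta(w,s_p\mathbf s)\ne0$ if $w^{-1}\alpha_p>0$, and $\Delta(s_pw,s_p\mathbf s)\ne0$ otherwise. If $\inner{\mu}{\alpha_p}>0$, then we are in the first case and $|\mu-s_p\sigma|<|\mu-\sigma|$, which is impossible. So $\inner{\mu}{\alpha_p}\le0$, and in either case we get a minimal counterexample with vectors $s_p\mu$ and $s_p\sigma$.

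The inversions of a suitable translation in $\widehat W$ along $\pm\sigma$ have as gradients exactly the roots $\gamma$ with $\inner{\sigma}{\gamma}<0$. A reduced word for it gives nodes $p_1,p_2,\dots$ such that $s_{p_1}\cdots s_{p_{j-1}}\alpha_{p_j}$ runs through these roots, with repetitions. Applying the previous paragraph to $p_1,p_2,\dots$ in turn, we find that $\inner{\sigma}{\gamma}<0$ implies $\inner{\mu}{\gamma}\le0$. Hence $\mu$ and $\sigma$ lie in a common closed Weyl chamber. They are $W$-conjugate, so $\mu=\sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:queue}}]
Start with an inner $\lambda$-chain $\Gamma_0$. For $k=1,\dots,n$, let $\Gamma_k$ be the extension of $\Gamma_{k-1}$ by $\varpi_k$. We claim that $\sum_{v[k]=\mathbf s}\Psi_{\Gamma_k}(v)$ equals $Z_{\Gamma_0}$ times the total mass of the sequences $(C_1,C'_1),\dots,(C_k,C'_k)$ which leave the particles at $\mathbf s$.

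This is clear for $k=0$. By \eqref{eq:transfer} and Proposition \ref{prop:KL}, the passage from $k-1$ to $k$ sums over the double columns $(C_k,C'_k)$, with their masses, and sends $w[k]$ first into $C_k$ and then into $C'_k$. In the first of these moves, particle $k$ takes the site left over by the others, wherever it starts. So the result depends only on $w[k-1]$, and the claim follows by induction. For $k=n$, the claim and Theorem \ref{thm:main} give the statement.
\end{proof}

\end{document}
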